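# The devil's staircase of parallel chip-firing on tori and other sparse graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Levine proved that the activity of parallel chip-firing on the complete graph converges to a devil's staircase. He left open the case of the torus, where the phenomenon was first observed. We prove convergence to a devil's staircase on the torus in every dimension $d\ge2$, when chips are added to a uniformly random element of the sandpile group, such as the stationary sandpile. The limit is given explicitly by the uniform spanning forest. It has a stair at every rational height, the stairs have full measure exactly when $d\le4$, and its critical exponent for $d=2$ is $5/8$. We also count the classes of each activity on every finite graph, prove mode locking for a family of i.i.d. initial states, and extend Levine's theorem to all graph sequences whose nontrivial random-walk eigenvalues tend to zero.

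## 1. Introduction

Let $G=(V,E)$ be a connected simple graph with $N\ge2$ vertices, $m$ edges and $\kappa$ spanning trees. A *configuration* is a function $\sigma\in\mathbb Z^V$, and $|\sigma|=\sum_v\sigma(v)$. In one step of *parallel chip-firing*, every vertex with $\sigma(v)\ge\deg v$ sends one chip to each neighbour. The *activity* $a(\sigma)$ is the long-run fraction of steps in which a vertex fires. It is the same for all vertices.

A *devil's staircase* is a continuous, nondecreasing, nonconstant function that is locally constant on a dense open set.

### Previous results

Bagnoli, Cecconi, Flammini and Vespignani [2] observed numerically that on the square torus the activity is a devil's staircase as a function of the chip density. The best rigorous results are the following.

- Levine [15, Theorem 8 and Proposition 10] proved convergence to a devil's staircase on $K_n$, under mild conditions on the initial states.
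- Kiss, Levine and Tóthmérész [14] extended this by graphon methods to $G(n,p)$ with $p$ fixed.
- On general graphs, Bu, Choi and Xu [6] found the sharp ranges of $|\sigma|$ that force activity $0$ or $1$. Wang and Lannan [20] recently proved the conjecture of Ji, Li and Wang that $2m-N<|\sigma|<2m$ forces activity $1/2$.

To my knowledge, no devil's staircase has been established for any sequence of bounded-degree graphs. On the torus, no stair was known at a height other than $0$, $1/2$ or $1$.

### New results

Write $\Delta f(v)=\sum_{w\sim v}(f(w)-f(v))$ and fix a vertex $o$. The sandpile group
$$\Gamma=\mathbb Z^V/(\Delta\mathbb Z^V+\mathbb Z\delta_o)$$
has order $\kappa$ by the matrix-tree theorem. Call a random configuration *equidistributed* if its image in $\Gamma$ is uniform.

One example is the stationary state of the abelian sandpile, that is, a uniform recurrent configuration with sink $o$ [7]. Another is a uniform superstable configuration, which has at most $m-N+1$ chips. In the parallel dynamics, $o$ is an ordinary vertex.

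For a spanning tree or forest $T$ and an edge $e=vw$ of the underlying graph, put
$$L_e=1+\operatorname{dist}_T(v,w)\in\{2,3,\dots,\infty\}.$$
If $e\notin T$ and $L_e<\infty$, this is the length of the cycle closed by $e$. Let $L$ be $L_e$ for a fixed edge of $\mathbb Z^d$, with $T$ the uniform spanning forest. For $0\le\rho<1$ define
$$g_\rho(\ell)=\frac{\lfloor\rho\ell\rfloor+\frac12}{\ell},\qquad g_\rho(\infty)=\rho,\qquad \Lambda_d(\rho)=d-\tfrac12+2d\,\mathbb E\,g_\rho(L).$$
Let $s_d(\lambda)=\sup\{\rho\in[0,1):\Lambda_d(\rho)\le\lambda\}$, with $\sup\emptyset=0$.

**Theorem 1 (the torus).** *Let $d\ge2$, and let $\sigma^0\ge0$ be equidistributed on $(\mathbb Z/n\mathbb Z)^d$. Obtain $\sigma^1,\sigma^2,\dots$ by adding chips one at a time, at any sequence of sites independent of $\sigma^0$.*

*(a) As $n\to\infty$,*
$$\sup_{j\ge0}\big|a(\sigma^j)-s_d(|\sigma^j|/n^d)\big|\to0\quad\text{in probability.}$$

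*(b) The function $s_d$ is a devil's staircase. For every reduced fraction $p/q\in(0,1)$, the stair $s_d^{-1}(p/q)$ is an interval of length*
$$2d\sum_{k\ge1}\frac{\mathbb P(L=kq)}{kq}>0 .$$
*If $I$ is a compact subset of its interior, then with probability tending to $1$ we have $a(\sigma^j)=p/q$ for all $j$ with $|\sigma^j|/n^d\in I$.*

*(c) The set $\{\lambda:s_d(\lambda)\notin\mathbb Q\}$ has Lebesgue measure $2d\,\mathbb P(L=\infty)$. This is zero for $d\le4$ and positive for $d\ge5$.*

*(d) For $d=2$, we have $s_2(\Lambda_2(0)+x)=x^{5/8+o(1)}$ as $x\downarrow0$.*

On $\mathbb Z^2$, the quantity $\mathbb E[1/L]$ is the looping rate, known to be $5/16$ (see [13]). So $s_2$ rises from density $17/8$ to density $39/8$, and its middle stair is $[23/8,33/8]$. The exponent $5/8$ is the value suggested by the analogy with charge-density waves [9].

The proof rests on an exact formula valid on every graph, which also gives the following count. The activity depends only on the *class* of $\sigma$ modulo $\Delta\mathbb Z^V$ (see Section 2). A *unicycle* is a connected spanning subgraph with exactly one cycle.

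**Theorem 2 (every graph).** *Let $p/q\in(0,1)$ be reduced, and let $\upsilon_q$ be the number of unicycles of $G$ whose cycle length is divisible by $q$. The number of classes with activity $p/q$ is*
$$2\upsilon_q+(N-1)\kappa\,\mathbf 1_{q=2}.$$
*In particular, for $q\ge3$, activity $p/q$ occurs on $G$ if and only if $G$ has a cycle of length divisible by $q$.*

Next we consider independent initial heights on the torus. Let $(\Pi_\lambda(v))_{\lambda\ge0}$, for $v\in V$, be independent Poisson processes of rate one.

**Theorem 3 (independent heights).**

*(a) Let $2\le d\le4$ and $\sigma_\lambda=\Pi_{h+\lambda}-h$. For every $\delta>0$ and every sufficiently large fixed integer $h$,*
$$\mathbb P\Big(\sup_{\lambda\ge0}|a(\sigma_\lambda)-s_d(\lambda)|>\delta\Big)\to0\quad\text{as }n\to\infty.$$

*(b) Let $d\ge2$ and $\sigma_\lambda=\Pi_\lambda+\xi$. Here the $\xi(v)$ are i.i.d. and independent of $\Pi$. Their law $\mu$ on $\mathbb Z$ has mean zero and satisfies $\mu(j\pm1)\ge c\,\mu(j)$ for all $j$ and some $c>0$. For every rational $\rho\in(0,1)$ there is $\omega>0$ such that, for all large $n$ and all $\lambda\ge0$,*
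$$\mathbb P\big(a(\sigma_{\lambda+\omega})>\rho\big)\le\mathbb P\big(a(\sigma_\lambda)\ge\rho\big).$$
*Consequently the stair $\{\lambda:a(\sigma_\lambda)=\rho\}$ has expected length at least $\omega-o(1)$.*

The noise $\xi$ in (b) may vanish at each site with probability arbitrarily close to $1$. I do not prove convergence of the activity diagram in (b), and I do not treat pure Poisson heights on an empty torus. Simulations [10] indicate that the threshold in that case differs slightly from $17/8$. The limit should therefore depend on the initial state, as it does on $K_n$.

The last result contains Levine's main theorem. Here loops are allowed, each contributing $1$ to the degree. Let $P$ be the simple random walk operator and $\pi$ its stationary law. Let $\gamma$ be the norm of $P$ on the mean-zero functions in $L^2(\pi)$.

Let $F:[0,1]\to[0,1]$ be continuous and nondecreasing, with $F(0)=0$ and $F(1)=1$. As in [15], put $\Phi(x)=\lceil x\rceil-F(\lceil x\rceil-x)$. For $y\in\mathbb R$, let $s(y)$ be the rotation number of $\Phi+y$.

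**Theorem 4 (expanders).** *Suppose $\gamma\le1/2$ and $0\le\sigma<\deg$. Put*
$$\beta=5\gamma^{2/3}+\sup_{0\le x\le1}\big|\pi\{v:\sigma(v)<x\deg v\}-F(x)\big|.$$
*Then for all $y\in[0,1]$,*
$$s(y-\beta)\le a(\sigma+\lfloor y\deg\rfloor)\le s(y+\beta).$$

Since $s$ is continuous, the activity diagrams converge uniformly to $s$ whenever $\beta\to0$. Levine's complete graph with loops is the case $\gamma=0$. The theorem also covers $G(n,p)$ whenever $np/\log n\to\infty$, since then $\gamma\to0$ in probability [12], whereas [14] requires dense graphs.

### Results used

We use three facts about the uniform spanning tree $T$.

**(T1)** ([17], [5]; see also [16, Chapter 10].) On the torus, $T$ converges locally to the uniform spanning forest of $\mathbb Z^d$. This forest is generated by Wilson's algorithm, rooted at infinity if $d\ge3$. It is a single one-ended tree for $2\le d\le4$, and it is disconnected for $d\ge5$. For $d=2$, the edges dual to the non-tree edges form a uniform spanning tree of the dual lattice.

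**(T2)** (Pemantle–Peres [18].) If $f:\{0,1\}^E\to\mathbb R$ is $C$-Lipschitz for the Hamming distance, then
$$\mathbb P(|f(T)-\mathbb Ef(T)|\ge t)\le2e^{-t^2/(8C^2N)}.$$

**(T3)** (Barlow–Croydon–Kumagai [4, Theorem 1.6]; used only for Theorem 1(d).) For distinct $x,y\in\mathbb Z^2$ and $t\ge2$,
$$\mathbb P\big(\operatorname{dist}_T(x,y)<t^{-1}\|x-y\|_\infty^{5/4}\big)\le Ce^{-ct^4},$$
$$\mathbb P\big(\operatorname{dist}_T(x,y)\ge t\|x-y\|_\infty^{5/4}\big)\le C(\log t)^Ct^{-3/5}.$$

## 2. Certificates for the activity

The height at $v$ always stays between $\min(\sigma(v),0)$ and $\max(\sigma(v),2\deg v-1)$. Hence every orbit is eventually periodic. The vector of firing counts over a period lies in $\ker\Delta$, so it is constant. Thus $a(\sigma)$ exists and is rational.

If $0<a(\sigma)<1$, every vertex both fires and waits at some time, after which its height lies in $[0,2\deg v-1]$. So a given graph has only finitely many activity values.

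Let $u_t(v)$ be the number of firings of $v$ in the first $t$ steps. Then $u_{t+1}=M(u_t)$, where
$$M(u)(v)=\operatorname{median}\Big\{u(v),\ \Big\lfloor\frac{\sigma(v)+\sum_{w\sim v}u(w)}{\deg v}\Big\rfloor,\ u(v)+1\Big\}.$$
The map $M$ is monotone in $u$ and in $\sigma$, and it commutes with adding integer constants. This has three standard consequences.

- The activity is nondecreasing in $\sigma$.
- If integer vectors $b_t$ satisfy $b_{t+1}\le M(b_t)$, then $b_t\le u_t+O(1)$. The same holds with both inequalities reversed.
- We have $a(\sigma+\Delta f)=a(\sigma)$ for $f\in\mathbb Z^V$. Indeed, adding $f$ to the firing counts of $\sigma+\Delta f$ gives an orbit of $M$.

For real weights $r_{vw}$ on ordered pairs of neighbours and for $\varphi:V\to\mathbb R$, define
$$D_r\varphi(v)=\sum_{w\sim v}\big\lceil\varphi(v)-\varphi(w)+r_{vw}\big\rceil .$$
This is nondecreasing in $r$, and $D_r(\varphi+f)=D_r\varphi-\Delta f$ for $f\in\mathbb Z^V$.

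**Lemma 5.** *Let all weights lie in $(0,1)$. If $\sigma\ge D_r\varphi$, then $a(\sigma)\ge\min r$. If $\sigma\le D_r\varphi-1$, then $a(\sigma)\le\max r$.*

*Proof.* By monotonicity in $r$ we may assume $r\equiv\rho$. Put $b_t=\lfloor\varphi+t\rho\rfloor$, so that $b_t\le b_{t+1}\le b_t+1$. For all reals $x,y$,
$$\lceil x-y\rceil-1\le\lfloor x\rfloor-\lfloor y\rfloor\le\lceil x-y\rceil.$$
Summing this over the neighbours of $v$ gives
$$\deg(v)\,b_{t+1}(v)\le D_\rho\varphi(v)+\sum_{w\sim v}b_t(w)\le\deg(v)\,(b_{t+1}(v)+1).$$
The first hypothesis therefore gives $M(b_t)\ge b_{t+1}$, and the second gives $M(b_t)\le b_{t+1}$. Since $b_t/t\to\rho$, both claims follow. ∎

Schedules of the form $\lfloor\varphi+t\rho\rfloor$ are familiar from Aubry–Mather theory [3] and from the link between edge reversal and circular colourings [21].

## 3. Thresholds and spanning trees

Fix an irrational $\rho\in(0,1)$. Choose an open interval $J$ with $\rho\in J\subset(0,1)$ that contains no activity value of $G$ and no fraction with denominator at most $N$. Choose symmetric edge weights $r_e\in J$ such that $1$ and the $r_e$ are linearly independent over $\mathbb Q$.

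For a spanning tree $T$, let $-\varphi_T(v)$ be the total weight of the path in $T$ from $v$ to $o$. Put
$$\sigma_T=D_r\varphi_T .$$
The next proposition is an analogue, for each $\rho$, of the burning bijection of Majumdar and Dhar [8].

**Proposition 6.** *The map $T\mapsto\sigma_T$ induces a bijection from spanning trees to $\Gamma$. Moreover,*
$$a(\sigma_T-\delta_o)<\rho<a(\sigma_T).$$

*Proof.* Call an ordered pair of neighbours $(v,w)$ *tight* for $\varphi$ if $\varphi(v)-\varphi(w)+r_{vw}\in\mathbb Z$. By linear independence, $(v,w)$ is tight for $\varphi_T$ exactly when $w$ is the parent of $v$ in $T$, rooted at $o$.

For small $\varepsilon>0$, the function $\psi=\varphi_T+\varepsilon\operatorname{dist}_T(\cdot,o)$ therefore satisfies $D_r\psi=\sigma_T+1-\delta_o$. Lemma 5 gives $a(\sigma_T)\ge\min r$ and $a(\sigma_T-\delta_o)\le\max r$. Since $J$ contains no activity value, the stated inequalities follow.

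As $|\Gamma|=\kappa$, it remains to prove injectivity. Suppose $\sigma_T$ and $\sigma_{T'}$ have the same image in $\Gamma$. Then $D_r\varphi=D_r\varphi'$ on $V\setminus\{o\}$, where $\varphi=\varphi_T$ and $\varphi'=\varphi_{T'}+f$ for some $f\in\mathbb Z^V$.

Suppose $v\ne o$ maximizes $\varphi-\varphi'$. Each term of $D_r\varphi(v)$ is at least the corresponding term of $D_r\varphi'(v)$, so all corresponding terms are equal. Let $w$ be the parent of $v$ in $T'$. The pair $(v,w)$ is tight for $\varphi'$, so equality of the ceilings forces
$$\varphi(v)-\varphi(w)=\varphi'(v)-\varphi'(w).$$
Thus $w$ is also a maximizer. Following $T'$, we find that $o$ is a maximizer.

By symmetry, $o$ is also a minimizer. So $\varphi-\varphi'$ is constant, the two functions have the same tight pairs, and $T=T'$. ∎

Define $K_\rho(\sigma)=|\sigma_T|$, where $T$ is the tree corresponding to the image of $\sigma$ in $\Gamma$. Writing $\sigma=\sigma_T+\Delta f+j\delta_o$, we have $j=|\sigma|-K_\rho(\sigma)$. Hence
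$$a(\sigma)>\rho\iff|\sigma|\ge K_\rho(\sigma).\tag{1}$$
If $\sigma$ is equidistributed, then $T$ is a uniform spanning tree. We write $K_\rho$ for the resulting random variable.

To compute $K_\rho$, group its terms by edges. We have $|\sigma_T|=\sum_eX_e(T)$, where for $e=vw$,
$$X_e(T)=\lceil r_e+\varphi_T(v)-\varphi_T(w)\rceil+\lceil r_e+\varphi_T(w)-\varphi_T(v)\rceil\in\{1,2,3\}.$$
For $e\in T$ we have $X_e=\lceil2r_e\rceil=\frac12+2g_\rho(2)$. For $e\notin T$, put $W_e(T)=X_e-1-2g_\rho(L_e)$. Then
$$|\sigma_T|=m-\frac{N-1}2+2\sum_{e\in E}g_\rho(L_e)+\sum_{e\notin T}W_e(T).\tag{2}$$

The key observation is that $W_e$ telescopes as the missing edge moves around a cycle. Let $U$ be a unicycle with cycle $v_0,v_1,\dots,v_\ell=v_0$, where $v_0$ is the cycle vertex nearest to $o$ in $U$. Put $e_i=v_{i-1}v_i$ and $T_i=U-e_i$.

**Lemma 7.** *We have $\sum_{i=1}^\ell W_{e_i}(T_i)=0$. The sum over any interval of indices in $\{1,\dots,\ell\}$ has absolute value at most $2$.*

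*Proof.* Let $t_i=r_{e_1}+\dots+r_{e_i}$, $R=t_\ell$ and $y_i=R-2t_i$. By linear independence, no $y_i$ is an integer. In $T_i$, the paths from $v_{i-1}$ and $v_i$ to $v_0$ have weights $t_{i-1}$ and $R-t_i$. Since $r_{e_i}=t_i-t_{i-1}$,
$$X_{e_i}(T_i)=\lceil y_{i-1}\rceil+\lceil-y_i\rceil=1+\lfloor y_{i-1}\rfloor-\lfloor y_i\rfloor .$$
The sum over all $i$ is $\ell+2\lfloor R\rfloor+1$. Since $R/\ell\in J$, we have $\lfloor R\rfloor=\lfloor\rho\ell\rfloor$. So the sum equals $\ell(1+2g_\rho(\ell))$, which proves the first claim.

Now take an interval of $k$ indices, and let $\bar r\in J$ be the mean weight of its edges. The sum of $W_{e_i}(T_i)$ over the interval is within $1$ of $2k(\bar r-g_\rho(\ell))$. Also $|\bar r-g_\rho(\ell)|\le1/(2\ell)$, because $\lfloor\bar r\ell\rfloor=\lfloor\rho\ell\rfloor$. ∎

Pairs $(T,e)$ with $e\notin T$ correspond bijectively to pairs $(U,i)$. So the last sum in (2) has mean zero, and
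$$\boxed{\ \mathbb EK_\rho=m-\frac{N-1}2+2\sum_{e\in E}\mathbb E\,g_\rho(L_e).\ }\tag{3}$$

**Proof of Theorem 2.** Take irrationals $\rho^-<p/q<\rho^+$ such that no other activity value, and no other fraction with denominator at most $N$, lies between them. Each element of $\Gamma$ lifts to exactly one class for each total number of chips. By (1) and (3), the number of classes with activity $p/q$ is
$$\kappa\,(\mathbb EK_{\rho^+}-\mathbb EK_{\rho^-})=2\sum_T\sum_{e\in E}\frac{\mathbf 1\{q\mid L_e\}}{L_e}.$$
The tree edges contribute $(N-1)\kappa\mathbf 1_{q=2}$. A unicycle with cycle length $\ell$ arises from exactly $\ell$ pairs $(T,e)$, so the other edges contribute $2\upsilon_q$. The last assertion follows because every cycle extends to a unicycle. ∎

**Proposition 8.** *Among graphs with a fixed bound on the degrees, $\operatorname{Var}K_\rho=o(N^2)$ as $N\to\infty$, uniformly in the graph and in the irrational $\rho$.*

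*Proof.* Fix $k\ge3$. Constants $C_k$ depend only on $k$ and the degree bound. We treat the two sums in (2) separately.

*The first sum.* Since $|g_\rho(\ell)-\rho|\le1/(2\ell)$, the sum $\sum_eg_\rho(L_e)$ is within $m/(2k)$ of
$$m\rho+\sum_e(g_\rho(L_e)-\rho)\mathbf 1\{L_e\le k\}.$$
Each term here depends only on the edges within distance $k$ of $e$. So this expression is a $C_k$-Lipschitz function of the edge set, and by (T2) its variance is at most $C_kN$.

*The second sum.* For $A\subset\{3,4,\dots\}$, let $Z_A=\sum_{e\notin T}W_e\mathbf 1\{L_e\in A\}$. Lemma 7 gives $|W_e|\le2$. Grouping the off-diagonal terms of $Z_A^2$ by $U=T+e$, we obtain
$$\mathbb EZ_A^2\le4m+\frac1\kappa\sum_U\sum_{f\notin U}S(U,f),$$
where $U$ runs over the unicycles with cycle length in $A$, and
$$S(U,f)=\sum_iW_{e_i}(T_i)\cdot W_f(T_i)\mathbf 1\{L_f(T_i)\in A\}.$$

Let $v_\alpha$ and $v_{\alpha'}$, with $0\le\alpha,\alpha'<\ell$, be the cycle vertices nearest in $U$ to the two endpoints of $f$. The paths in $T_i$ from these endpoints to $o$ depend on $i$ only through whether $i\le\alpha$ and whether $i\le\alpha'$. These two paths determine $W_f(T_i)$ and $L_f(T_i)$. So the second factor in $S(U,f)$ is constant on each of at most three intervals of indices, and Lemma 7 gives $|S(U,f)|\le12$.

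If $\alpha=\alpha'$, then neither $L_f(T_i)$ nor the increment of $\varphi_{T_i}$ across $f$ depends on $i$. In that case $S(U,f)=0$.

The cycle lengths of all unicycles sum to $\kappa(m-N+1)\le\kappa m$. For $A=\{k+1,k+2,\dots\}$ there are thus at most $\kappa m/k$ unicycles in the sum, and
$$\mathbb EZ_A^2\le4m+12m^2/k.$$
For $A=\{3,\dots,k\}$, a nonzero $S(U,f)$ requires $\alpha\ne\alpha'$ and $L_f(T_i)\le k$ for some $i$. Then $f$ is within distance $k$ of the cycle of $U$, which leaves at most $C_k$ choices of $f$. So in this case $\mathbb EZ_A^2\le C_km$.

Altogether $\operatorname{Var}K_\rho\le C_kN+Cm^2/k$, with $C$ an absolute constant. Let $N\to\infty$ and then $k\to\infty$. ∎

## 4. Proof of Theorem 1

### The shape of $s_d$

We first check that $\mathbb P(L=2q)>0$ for every $q\ge2$. Take the boundary cycle of a rectangle of $2\times q$ vertices, and let $xy$ be one of its edges. With positive probability, the first walk in Wilson's algorithm goes from $x$ to $y$ the long way around this cycle. For $d=2$ we root the algorithm at $y$. For $d\ge3$ we also require that the walk never returns to the rectangle, which has positive probability by transience. In both cases $L_{xy}=2q$.

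The function $\Lambda_d$ is nondecreasing and right-continuous. Its jump at $p/q$ is
$$2d\sum_{k\ge1}\frac{\mathbb P(L=kq)}{kq}>0.$$
Hence $\Lambda_d$ is strictly increasing, $s_d$ is continuous, and
$$s_d^{-1}(p/q)=[\Lambda_d(p/q-),\Lambda_d(p/q)].$$
Also $s_d=0$ up to $\Lambda_d(0)$, and $s_d=1$ from $\Lambda_d(1-)$ on. An open interval on which $s_d$ is not constant contains a whole stair. So $s_d$ is a devil's staircase.

Exactly $\ell-1$ rationals in $(0,1)$ have reduced denominator dividing $\ell$. The stairs at heights in $(0,1)$ therefore have total length $2d\,\mathbb E[(L-1)/L;\,L<\infty]$. On the other hand,
$$\Lambda_d(1-)-\Lambda_d(0)=2d\,\mathbb E\big[(L-1)/L;\,L<\infty\big]+2d\,\mathbb P(L=\infty).$$
By (T1) and symmetry, $\mathbb P(L=\infty)>0$ exactly when $d\ge5$. This proves (c).

### Convergence

Here $N=n^d$ and $m=dN$. By (T1), $\mathbb P(L_e=\ell)\to\mathbb P(L=\ell)$ for each finite $\ell$. Combining this with $|g_\rho(\ell)-\rho|\le1/(2\ell)$, formula (3) and Proposition 8, we get for each irrational $\rho$
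$$K_\rho/N\to\Lambda_d(\rho)\quad\text{in probability.}\tag{4}$$

Each $\sigma^j$ is equidistributed. Fix $\varepsilon>0$, and consider the indices $j$ that are multiples of $\lfloor\varepsilon N\rfloor$, up to the first one exceeding $(\Lambda_d(\rho)+\varepsilon)N$. Their number is bounded. So with probability tending to $1$, we have $|K_\rho(\sigma^j)/N-\Lambda_d(\rho)|<\varepsilon$ at all of them. On this event, (1) and the monotonicity of $a(\sigma^j)$ in $j$ give, for every $j\ge0$,
$$\frac{|\sigma^j|}N\ge\Lambda_d(\rho)+2\varepsilon\ \Rightarrow\ a(\sigma^j)>\rho,\qquad\frac{|\sigma^j|}N\le\Lambda_d(\rho)-2\varepsilon\ \Rightarrow\ a(\sigma^j)<\rho.\tag{5}$$

Given $\delta>0$, choose irrationals $\rho_1<\dots<\rho_k$ that cut $[0,1]$ into pieces shorter than $\delta/2$. Choose $\varepsilon$ so that $2\varepsilon<\Lambda_d(\rho_{i+1})-\Lambda_d(\rho_i)$ for all $i$. Suppose (5) holds for every $\rho_i$, and put $\lambda=|\sigma^j|/N$.

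- If $s_d(\lambda)>\rho_{i+1}$, then $\lambda\ge\Lambda_d(\rho_{i+1})$, so $a(\sigma^j)>\rho_i$.
- If $s_d(\lambda)<\rho_i$, then $\lambda<\Lambda_d(\rho_i)$, so $a(\sigma^j)<\rho_{i+1}$.

Hence $|a(\sigma^j)-s_d(\lambda)|\le\delta$ for all $j$. This proves (a).

To finish (b), choose irrationals $\rho_n^-<p/q<\rho_n^+$ tending to $p/q$, with no other activity value of the $n$-th torus between them. Proposition 8 is uniform in $\rho$, so the proof of (4) gives
$$K_{\rho_n^-}/N\to\Lambda_d(p/q-),\qquad K_{\rho_n^+}/N\to\Lambda_d(p/q).$$
The proof of (5) now shows that, with probability tending to $1$, we have $\rho_n^-<a(\sigma^j)<\rho_n^+$ whenever $|\sigma^j|/N\in I$. This forces $a(\sigma^j)=p/q$.

### The exponent

Let $d=2$. We claim that
$$\mathbb P(L\ge t)=t^{-3/5+o(1)}.\tag{6}$$
The upper bound is contained in (T3). For the lower bound, let $R$ be a large even integer, and measure lattice distances in the sup norm. By (T3) and a union bound, with probability $1-o(R^{-1})$ all pairs $x,y$ in a given box of radius $2R$ satisfy
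$$\operatorname{dist}_T(x,y)\ge\|x-y\|_\infty^{5/4}/\log R.\tag{7}$$
The same holds for the dual tree.

Each dual vertex has a unique ray to infinity in the dual tree. The *past* of a dual vertex $z$ is the set of dual vertices whose rays pass through $z$.

Let each dual vertex $x$ send unit mass to every vertex on its ray, from the first one at distance $R$ from $x$ to the first one at distance $2R$. By (7), the expected mass sent is at least $(1-o(1))R^{5/4}/\log R$. A vertex receives mass at most $(4R+1)^2$, and it receives none unless its past has diameter at least $R$. By translation invariance, the expected masses sent and received are equal. So the past of a given $z$ has diameter at least $R$ with probability at least $cR^{-3/4}/\log R$.

The first edge of the ray from $z$ crosses one of the four edges of the face $z$; call it $e$. The cycle closed by $e$ is crossed by no other edge of the dual tree, so it encloses the past of $z$. If that past has diameter at least $R$, the cycle contains a vertex at distance $R/2$ from an endpoint of $e$. Applying (7) to the primal tree gives
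$$\mathbb P\big(L\ge(R/2)^{5/4}/\log R\big)\ge c'R^{-3/4}/\log R.$$
This proves (6).

Finally, $x/2\le\lfloor x\rfloor\le x$ for $x\ge1$. Therefore
$$\Lambda_2(\rho)-\Lambda_2(0)=4\,\mathbb E\big[\lfloor\rho L\rfloor/L\big]\asymp\rho\,\mathbb P(L\ge1/\rho)=\rho^{8/5+o(1)}.$$
Inverting this relation gives (d). ∎

**Remark.** The proof of (a) applies to any bounded-degree sequence with $N\to\infty$, provided the mean degree tends to some $D$ and $L_e$, at a uniform edge, converges in law to an unbounded $L\in\{2,\dots,\infty\}$. One simply replaces $2d$ by $D$. For $D$-regular graphs with $D\ge3$ and girth tending to infinity, this gives $\Lambda(\rho)=D/2+(D-2)\rho+\lfloor2\rho\rfloor$. In that case the only stair at a height in $(0,1)$ is at $1/2$.

## 5. Proof of Theorem 3

### Part (a)

We show that (4) holds with an exponentially small failure probability, and then change measure.

Call an edge $e$ *$k$-good* if $L_e\le k$ and deleting the edges of the tree path between its endpoints leaves at most one component with more than $k$ vertices. This event depends only on $T$ within distance $2k+1$ of $e$. For $d\le4$ the limit forest is a one-ended tree, so
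$$\lim_{k\to\infty}\lim_{n\to\infty}\mathbb P(e\text{ is $k$-good})=1.$$

Suppose $e$ is $k$-good and farther than $2k$ from $o$. Then $o$ lies in the unique large component, so $X_e$ is also determined by $T$ near $e$. Put $X_e^-=X_e^+=X_e$ in this case, and $X_e^-=1$, $X_e^+=3$ otherwise. Then
$$\sum_eX_e^-\le K_\rho\le\sum_eX_e^+.$$
Both bounds are sums of bounded local functions, hence $C_k$-Lipschitz. For large $k$ and $n$, their means differ by at most $\varepsilon N/4$. Since $\mathbb EK_\rho/N\to\Lambda_d(\rho)$, (T2) gives a constant $c=c(\rho,\varepsilon)>0$ such that for large $n$,
$$\mathbb P\big(|K_\rho/N-\Lambda_d(\rho)|>\varepsilon\big)\le e^{-cN}.\tag{8}$$

The characters of $\Gamma$ are the maps $\sigma\mapsto e^{2\pi i\langle\theta,\sigma\rangle}$ with $\theta\in(-\frac12,\frac12]^V$, $\theta(o)=0$ and $\Delta\theta\in\mathbb Z^V$; compare [11]. On this set of $\theta$ the map $\theta\mapsto\Delta\theta$ is injective, and $\|\Delta\theta\|_2\le4d\|\theta\|_2$. Since $1-\cos2\pi x\ge8x^2$ for $|x|\le\frac12$,
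$$\big|\mathbb Ee^{2\pi i\langle\theta,\sigma_\lambda\rangle}\big|\le e^{-8h\|\theta\|_2^2}\le e^{-h\|\Delta\theta\|_2^2/(2d^2)}.$$
By Fourier inversion, the image of $\sigma_\lambda$ in $\Gamma$ has density at most
$$\Big(\sum_{j\in\mathbb Z}e^{-hj^2/(2d^2)}\Big)^N$$
with respect to the uniform law. For large fixed $h$ this is at most $e^{cN/2}$. By (8), we then have $|K_\rho(\sigma_\lambda)/N-\Lambda_d(\rho)|\le\varepsilon$ with probability tending to $1$.

Also $|\sigma_\lambda|/N\to\lambda$ in probability. Apply (1) at $\lambda=\Lambda_d(\rho)\pm2\varepsilon$ and use monotonicity in $\lambda$. This gives (5) for $\sigma_\lambda$, with $\lambda$ in place of $|\sigma^j|/N$. The argument following (5) uses only finitely many values of $\rho$, so it completes the proof. ∎

### Part (b)

We use the enhancement method of Aizenman and Grimmett [1]. Let $\rho=p/q$. Choose $\varepsilon>0$, depending on $n$, so that $(\rho,\rho+2\varepsilon)\subset(0,1)$ contains no activity value. For $S\subset V$, let $D^S$ be $D_r$ with $r_{vw}=\rho+\varepsilon\mathbf 1_S(v)$, and put
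$$\mathcal A(S)=\{\sigma:\sigma\ge D^S\varphi\text{ for some }\varphi\}.$$
This event is increasing in $\sigma$ and decreasing in $S$. Moreover,
$$\{a>\rho\}\subset\mathcal A(S)\subset\{a\ge\rho\}.\tag{9}$$
The second inclusion is Lemma 5. For the first, apply Section 3 with $J\subset(\rho+\varepsilon,\rho+2\varepsilon)$. If $a(\sigma)>\rho$, then $\sigma=\sigma_T+\Delta f+j\delta_o$ with $j\ge0$, and so $\sigma\ge D^S(\varphi_T-f)$.

**Lemma 9.** *Let $C$ be a cycle of length $2q$ through a vertex $x$. Suppose $\sigma\in\mathcal A(S)$ and $\sigma-\delta_x\notin\mathcal A(S)$. Then there is a configuration $\sigma'$, equal to $\sigma$ off $C$ and with $|\sigma'(v)-\sigma(v)|\le6d$ on $C$, such that*
$$\sigma'\in\mathcal A(S\setminus C)\quad\text{and}\quad\sigma'\notin\mathcal A(S\cup C).$$

*Proof.* For nonempty $B\subset V$ and $\theta:B\to\mathbb R$, let $\mathcal F(B,\theta)$ be the set of $f:V\to\mathbb R$ with $f\le\theta$ on $B$ and $D^Sf\le\sigma$ off $B$.

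This set is closed under pointwise maxima. It is closed under limits because the ceiling function is lower semicontinuous. It is bounded above by the maximum principle, since $-\Delta f\le\sigma$ off $B$. So if it is nonempty, it has a largest element. That element equals $\theta$ on $B$, since raising values on $B$ preserves the constraints off $B$.

Choose $f$ with $D^Sf\le\sigma$ and $f(x)=0$, and let $\varphi\ge f$ be the largest element of $\mathcal F(\{x\},0)$. Then $D^S\varphi(x)\le D^Sf(x)\le\sigma(x)$. Equality holds because $\sigma-\delta_x\notin\mathcal A(S)$. For $v\ne x$, raising $\varphi(v)$ by $1$ must violate the constraint at $v$. Hence
$$\sigma-2d\le D^S\varphi\le\sigma\quad\text{on }V.\tag{10}$$

Write $C=(c_i)_{i\in\mathbb Z/2q\mathbb Z}$. Choose $\theta(c_i)\in(\varphi(c_i)-1,\varphi(c_i)]$ with $\theta(c_i)\equiv i\rho\pmod1$, which is consistent because $2q\rho\in\mathbb Z$. The set $\mathcal F(C,\theta)$ contains $\varphi-1$; let $\psi$ be its largest element. Since $\max(\varphi,\psi)\in\mathcal F(\{x\},0)$, we have
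$$\varphi-1\le\psi\le\varphi.$$

Define $\sigma'=D^\emptyset\psi$ on $C$ and $\sigma'=\sigma$ elsewhere. Corresponding terms of $D^\emptyset\psi$ and $D^S\varphi$ differ by at most $2$, so (10) gives the bound $6d$. The function $\psi$ shows that $\sigma'\in\mathcal A(S\setminus C)$.

Suppose that $D^{S\cup C}f\le\sigma'$ for some $f$. Add a constant to $f$ so that $\max_C(f-\theta)=0$, and let the maximum be attained at $c_i$. Then $f\in\mathcal F(C,\theta)$, so $f\le\psi$, with equality at $c_i$. Since $\psi(c_i)-\psi(c_{i+1})+\rho$ is an integer,
$$D^{S\cup C}f(c_i)\ge D^{S\cup C}\psi(c_i)\ge D^\emptyset\psi(c_i)+1=\sigma'(c_i)+1.$$
This is a contradiction. ∎

Let $S$ contain each vertex independently with probability $t$, independently of the chips. Put $Q(\lambda,t)=\mathbb P(\sigma_\lambda\in\mathcal A(S))$. Russo's formulas give
$$\partial_\lambda Q=\sum_x\mathbb P\big(\sigma_\lambda+\delta_x\in\mathcal A(S),\ \sigma_\lambda\notin\mathcal A(S)\big),$$
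$$-\partial_tQ=\sum_v\mathbb P\big(\sigma_\lambda\in\mathcal A(S\setminus\{v\}),\ \sigma_\lambda\notin\mathcal A(S\cup\{v\})\big).$$

For $n>q$, let $C_x\ni x$ be the translates of a fixed cycle of length $2q$. Given $(\sigma_\lambda,S)$ in the $x$-th event of the first sum, apply Lemma 9 to $\sigma_\lambda+\delta_x$. Then add the vertices of $C_x$ to $S\setminus C_x$ one at a time. This produces a pair $(\sigma',S')$ in the $v$-th event of the second sum, for some $v\in C_x$.

The two pairs agree off $C_x$, and their heights differ by at most $6d+1$. So this map is boundedly many-to-one. The one-site law of $\sigma_\lambda$ is a mixture of translates of $\mu$, so it satisfies the same ratio bound as $\mu$. For $t\in[\frac14,\frac34]$, the map therefore changes probabilities by at most a bounded factor. Each $v$ lies on exactly $2q$ of the cycles $C_x$. Consequently
$$\partial_\lambda Q\le-B\,\partial_tQ\qquad\text{for }\tfrac14\le t\le\tfrac34,$$
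where $B$ depends only on $c$, $d$ and $q$.

It follows that $Q(\lambda+\tau/B,\frac14+\tau)$ is nonincreasing for $\tau\in[0,\frac12]$. With $\omega=1/(2B)$, (9) gives
$$\mathbb P(a(\sigma_{\lambda+\omega})>\rho)\le Q(\lambda+\omega,\tfrac34)\le Q(\lambda,\tfrac14)\le\mathbb P(a(\sigma_\lambda)\ge\rho).$$

Finally, put $H(\lambda)=\mathbb P(a(\sigma_\lambda)\ge\rho)$. This is nondecreasing and tends to $1$. By the inequality just proved and monotonicity, the expected length of the stair is at least
$$\int_0^\infty\big(H(\lambda)-H(\max(\lambda-\omega,0))\big)\,d\lambda=\omega\,(1-H(0)).$$
By (1) and $X_e\ge1$, positive activity requires at least $m=dN$ chips. Since $\mu$ has mean zero, $H(0)\to0$. ∎

## 6. Proof of Theorem 4

Put $\eta=\sigma/\deg\in[0,1)^V$. The configuration $\sigma+\lfloor y\deg\rfloor$ and all its iterates have heights in $[0,2\deg-1]$. Its firing counts therefore satisfy
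$$u_{t+1}=\lfloor\eta+y+Pu_t\rfloor,\qquad u_0=0.$$
Let $\bar u_t=\mathbb E_\pi u_t$ and $z_t=Pu_t-\bar u_t$, and take norms in $L^2(\pi)$. Since $|u_{t+1}-y-Pu_t|\le1$ pointwise,
$$\|u_{t+1}-\bar u_{t+1}\|\le\gamma\|u_t-\bar u_t\|+1.$$
Hence $\|u_t-\bar u_t\|\le2$ and $\|z_t\|\le2\gamma$ for all $t$.

For real $x,z$ and $0<\varepsilon\le1$,
$$\lfloor x-\varepsilon\rfloor-z^2/\varepsilon^2\le\lfloor x+z\rfloor\le\lfloor x+\varepsilon\rfloor+z^2/\varepsilon^2.\tag{11}$$
The upper bound is clear for $z\le\varepsilon$. For $z>\varepsilon$ it follows from $\lceil z-\varepsilon\rceil\le z-\varepsilon+1\le z/\varepsilon\le z^2/\varepsilon^2$. The lower bound is the upper bound applied to $(x+z-\varepsilon,-z)$.

Let $\delta$ be the supremum in the definition of $\beta$. For $x\in[0,1]$ we have $\mathbb E_\pi\lfloor\eta+x\rfloor=1-\pi\{\eta<1-x\}$. By periodicity,
$$\big|\mathbb E_\pi\lfloor\eta+x\rfloor-\Phi(x)\big|\le\delta\quad\text{for all }x\in\mathbb R.$$
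Take $\varepsilon=\gamma^{2/3}$, so that $\|z_t\|^2/\varepsilon^2\le4\varepsilon$. Averaging (11) gives
$$\Phi(\bar u_t+y-\varepsilon)-\delta-4\varepsilon\le\bar u_{t+1}\le\Phi(\bar u_t+y+\varepsilon)+\delta+4\varepsilon.$$
If $\gamma=0$, this holds directly because $z_t=0$.

Thus $x_t^\pm=\bar u_t+y\pm\varepsilon$ satisfy
$$x^+_{t+1}\le\Phi(x_t^+)+y+\beta,\qquad x^-_{t+1}\ge\Phi(x_t^-)+y-\beta.$$
Since $\Phi$ is nondecreasing, we may iterate these inequalities. Dividing by $t$ and letting $t\to\infty$ proves the theorem. ∎
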